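\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\X}{\mathfrak X}\newcommand{\mm}{\mathfrak m}
\newcommand{\bt}{\boldsymbol t}\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}\newcommand{\bq}{\boldsymbol q}
\newcommand{\bk}{\boldsymbol k}\newcommand{\bb}{\boldsymbol b}
\newcommand{\ba}{\boldsymbol\alpha}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\osc}{osc}

\title[Uniform multiplicative approximation and Kesten's theorem]{A zero-one law for uniform multiplicative approximation and Kesten's theorem for fixed boxes}
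\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve two problems on small denominators. First, we give an integral test that decides which improvements of the multiplicative Dirichlet theorem hold for almost every matrix. This sharpens a theorem of Bandi, Fregoli and Kleinbock (2025) to an exact criterion. Second, we prove a Cauchy limit law for the discrepancy of a random Kronecker sequence in dimension $d\ge2$, for every fixed box and starting point. Dolgopyat and Fayad (2020) needed both to be random.

Both proofs separate the scales at which a family of non-smooth observables oscillates.
\end{abstract}

\maketitle

\section{Introduction}

Let $m,n$ be positive integers with $N=m+n\ge3$, and let $\X=SL_N(\R)/SL_N(\Z)$. A real $m\times n$ matrix $A$ gives a unimodular lattice
\[\Lambda_A=\{(A\bq+\boldsymbol p,\bq):\boldsymbol p\in\Z^m,\ \bq\in\Z^n\}\in\X.\]
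Its orbit under a cone in the full diagonal group governs the function
\[\mm_A(Q)=\min\Big\{\prod_{i=1}^m\|(A\bq)_i\|:\ \bq\in\Z^n\setminus\{0\},\ \Pi_+(\bq)<Q\Big\}.\]
Here $\|\cdot\|$ is the distance to $\Z$ and $\Pi_+(\bq)=\prod_j\max(1,|q_j|)$. Dirichlet's theorem gives $\mm_A(Q)\ll1/Q$. For a positive non-increasing function $\psi$, put
\[D^\times(\psi)=\{A:\mm_A(Q)<\psi(Q)\text{ for all sufficiently large real }Q\}.\]

The metric theory of multiplicative inequalities with infinitely many solutions goes back to Gallagher \cite{Ga}. The uniform problem, where a solution is required for \emph{all} large $Q$, is much younger. Kleinbock and Wadleigh \cite{KW} found the zero-one law for $m=n=1$, and Kleinbock, Str\"ombergsson and Yu \cite{KSY} treated weighted norms in higher dimension. Bandi, Fregoli and Kleinbock \cite{BFK} proved that $D^\times(\psi)$ has full measure for $\psi(x)=x^{-1}(\log x)^{-1+\epsilon}$. This led them to the uniform Littlewood conjecture, which has since been disproved by Schleischitz \cite{Sc} (see also \cite{Sh}). Their theorem leaves open the uniform counterpart of Gallagher's theorem, that is, an exact criterion on $\psi$. Our first result supplies it. Set
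\[c_{m,n}=\frac{2^{N-1}}{\zeta(N)\,(m-1)!\,(n-1)!},\qquad \lambda_\psi(x)=c_{m,n}\,x(\log x)^{N-2}\psi(x).\]

\begin{theorem}\label{thm:law}
Let $\psi$ be positive and non-increasing. If
\[\lim_{x\to\infty}\lambda_\psi(x)=\infty\quad\text{and}\quad\int^\infty\lambda_\psi(x)e^{-\lambda_\psi(x)}\,\frac{dx}x<\infty,\]
then $D^\times(\psi)$ has full Lebesgue measure. Otherwise it has measure zero.
\end{theorem}

For $\lambda_\psi(x)=\log\log x+a\log\log\log x$ the integral converges exactly when $a>2$. Hence:

\begin{corollary}
For almost every $A$,
\[\limsup_{Q\to\infty}\frac{c_{m,n}Q(\log Q)^{N-2}\mm_A(Q)-\log\log Q}{\log\log\log Q}=2.\]
In particular, almost every $(\alpha,\beta)\in\R^2$ satisfies
\[\limsup_{Q\to\infty}\frac{Q\log Q}{\log\log Q}\min_{1\le q<Q}\|q\alpha\|\,\|q\beta\|=\frac{\zeta(3)}4.\]
\end{corollary}

Theorem \ref{thm:law} rests on the following estimate, in which $\PP$ is Lebesgue measure on the torus $\mathcal Y=M_{m,n}(\R/\Z)$.

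\begin{theorem}\label{thm:tail}
There is $\kappa>0$ such that, uniformly for $0\le\lambda\le(1+\kappa)\log\log Q$,
\[\PP\{A:c_{m,n}Q(\log Q)^{N-2}\mm_A(Q)\ge\lambda\}=e^{-\lambda}\big(1+O((\log Q)^{-\kappa})\big).\]
\end{theorem}

\begin{remark}
(1) Poisson limit theorems for higher rank diagonal actions were proved in \cite{DF,BG23}. For Theorem \ref{thm:law} a limit law is not enough, because the relevant probabilities are smaller than $1/\log Q$.

(2) The test has the same form as that of Robbins--Siegmund and Klass \cite{RS,Kl} for extremes of independent variables. Our choice of checkpoints in \S\ref{sec:law} is modelled on Klass's.
\end{remark}

Our second theme is the discrepancy of Kronecker sequences. By a box we mean any parallelepiped $P\subset\R^d$ of positive volume. Put
\[f_P(\bx)=\#\big((\bx+\Z^d)\cap P\big)-\vol P,\qquad S_Q(\ba,\bx)=\sum_{q=1}^Qf_P(\bx+q\ba).\]
For $d=1$, Kesten \cite{Ke} showed that $S_Q/\log Q$ has a Cauchy limit law when $(\alpha,x)$ is uniformly distributed. For $d\ge2$, Beck \cite{Be} found the almost sure order of the discrepancy. Dolgopyat and Fayad \cite{DF} then proved a Cauchy law for $S_Q/(\log Q)^d$, with randomness in $\ba$, in $\bx$, and in the side lengths and a linear deformation of the box; see \cite{DFs} for the surrounding open problems. To our knowledge the direct analogue of Kesten's theorem, with a fixed box, has remained open. We show that only $\ba$ needs to be random.

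\begin{theorem}\label{thm:kesten}
Let $d\ge2$. For every box $P$ and every $\bx\in\R^d$ there is $\rho\ge0$ such that
\[\lim_{Q\to\infty}\int_{[0,1]^d}\exp\Big(it\frac{S_Q(\ba,\bx)}{(\log Q)^d}\Big)d\ba=e^{-\rho|t|}\qquad(t\in\R).\]
If the vertices of $P$ are distinct modulo $\Z^d$, then $\rho>0$. For given $P$, the number $\rho$ is the same for all $\bx$ outside a countable set. Thus the Cauchy law also holds for uniformly distributed $(\ba,\bx)$.
\end{theorem}

The constant $\rho$ is given in \eqref{eq:rho}.

Our starting point is the method of Yang and Zhang \cite{YZ}, built on the almost smooth functions of \cite{KM96}. They approximate a rough observable by smooth ones whose norms grow polynomially in time, absorb this growth in the exponential error of double equidistribution, and conclude by Borel--Cantelli. We apply this to polynomially many rare events, spread over a codimension one slice of the cone. The events are ordered by the scale at which they depend on one entry of $A$. Translating that entry leaves the coarse events almost unchanged and averages out the fine ones. Such averaging along one root is the device behind multiple mixing in \cite{BEG,BG19}. Here one or two events are decoupled from \emph{all} coarser events at once, so correlations of growing order are never needed. Theorem \ref{thm:kesten} follows the same scheme, with exact pairwise independence in place of double equidistribution. Its reduction to resonant frequencies follows the strategy of \cite{Ke,DF}.

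\subsection{Notations and conventions}
Implied constants may depend on $m,n$, and in Section \ref{sec:kesten} on $P$. We write $\Pi(\bx)=\prod_i|x_i|$ and $e(x)=e^{2\pi ix}$. For $V,W\subset\mathcal Y$ we put $\cov(V,W)=\PP(V\cap W)-\PP(V)\PP(W)$. All sets are Borel. A quantity is \emph{negligible} if it is $O_B(T^{-B})$ for every $B$.

\subsection{Overview of the paper}
Section \ref{sec:prelim} states the results we quote. Section \ref{sec:dec} proves a Poisson estimate for almost smooth sets. Section \ref{sec:mult} deduces Theorems \ref{thm:tail} and \ref{thm:law}, and Section \ref{sec:kesten} proves Theorem \ref{thm:kesten}.

\section{Preliminaries}\label{sec:prelim}

Let $\mu$ be the invariant probability measure on $\X$. We give $\X$ the distance induced by a right invariant Riemannian metric on $G=SL_N(\R)$.

\subsection{Effective equidistribution and mixing}
A \emph{time} is a vector $\bt\in\R^N$ with $t_1+\dots+t_m=t_{m+1}+\dots+t_N$. Put
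\begin{gather*}
a_{\bt}=\operatorname{diag}(e^{t_1},\dots,e^{t_m},e^{-t_{m+1}},\dots,e^{-t_N}),\qquad\lfloor\bt\rfloor=\min_lt_l,\\
\tau_{ij}(\bt)=t_i+t_{m+j}\quad(i\le m,\ j\le n),\qquad|\bt|=\max_{i,j}|\tau_{ij}(\bt)|.
\end{gather*}
Then $|\cdot|$ is a norm on times. Let $\mathcal N_l(f)$ be the maximum of the supremum norm, the Lipschitz constant and the $L^2$ Sobolev norm of order $l$ of $f$.

\begin{theorem}[Kleinbock--Margulis]\label{thm:KM}
There are $l\in\mathbb N$ and $\delta>0$ such that for all $f,f'\in C_c^\infty(\X)$, all $g\in G$ and all times with $\lfloor\bt\rfloor>0$,
\begin{align*}
\int_{\mathcal Y}f(a_{\bt}\Lambda_A)\,dA&=\mu(f)+O\big(e^{-\delta\lfloor\bt\rfloor}\mathcal N_l(f)\big),\\
\int_\X f(gx)f'(x)\,d\mu(x)&=\mu(f)\mu(f')+O\big(\|g\|_{\rm op}^{-\delta}\mathcal N_l(f)\mathcal N_l(f')\big).
\end{align*}
\end{theorem}

The first estimate is \cite[Theorem 1.3]{KM12}, combined with a partition of unity on $\mathcal Y$. The dependence on $f$ is the one given by the proof there (compare \cite[\S2]{BG19}). The second is \cite[Corollary 3.5]{KM99}.

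\subsection{Mean values}
For $R=-R\subset\R^N$, let $[R]\subset\X$ be the set of lattices with a primitive vector in $R$. We call $p(R)=\vol(R)/(2\zeta(N))$ the \emph{mass} of $R$. By Siegel's formula \cite{Si}, $p(R)$ is the mean number of pairs $\pm\boldsymbol v$ of primitive vectors in $R$. By Rogers' formula \cite{Ro}, valid since $N\ge3$, the mean number of linearly independent pairs of lattice vectors in $R\times R'$ is $\vol(R)\vol(R')$. Hence, for disjoint symmetric sets $R,R'$,
\begin{equation}\label{eq:rogers}
\mu([R])=p(R)+O(p(R)^2),\qquad\mu([R]\cap[R'])\ll p(R)p(R').
\end{equation}

\section{A Poisson estimate for almost smooth sets}\label{sec:dec}

\begin{definition}
For $E\subset\X$, let $\partial_rE$ be the set of points within distance $r$ of both $E$ and $\X\setminus E$. Given $K\ge1$, we call $E$ \emph{$K$-almost smooth} if $\mu(\partial_rE)\le Kr$ for all $r>0$.
\end{definition}

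The constant $K$ is preserved by complements and is subadditive under unions and intersections. Passing from $E$ to $gE$ multiplies it by at most $\|\operatorname{Ad}g^{-1}\|_{\rm op}$.

\begin{example}\label{ex}
Let $R=-R\subset[-C,C]^N$ be a Boolean combination of at most $C$ convex sets. Then $[R]$ is $O_C(1)$-almost smooth. Indeed, for $r\le1$ every lattice in $\partial_r[R]$ has a primitive vector within $O_C(r)$ of the boundary of $R$. This neighbourhood has volume $O_C(r)$, so Siegel's formula gives the claim.
\end{example}

Write $E(\bt)=\{A\in\mathcal Y:a_{\bt}\Lambda_A\in E\}$.

\begin{lemma}\label{lem:sets}
There is $\delta\in(0,1/2)$ such that for $K$-almost smooth $E$, $g\in G$ and $\lfloor\bt\rfloor>0$,
\[\PP(E(\bt))=\mu(E)+O(Ke^{-\delta\lfloor\bt\rfloor}),\qquad\mu(E\cap gE)=\mu(E)^2+O(K\|g\|_{\rm op}^{-\delta}).\]
\end{lemma}

\begin{proof}
For $0<r\le1$ take a compact subset of $E\setminus\partial_rE$ of measure at least $\mu(E)-2Kr$. Convolve its indicator with a bump function of integral one, supported in the $r$-ball of $G$. The result $f\in C_c^\infty(\X)$ satisfies $0\le f\le1_E$, $\mu(1_E-f)\le2Kr$ and $\mathcal N_l(f)\ll r^{-O(1)}$. Apply Theorem \ref{thm:KM}, with $r$ a small power of $e^{-\lfloor\bt\rfloor}$ or of $\|g\|_{\rm op}^{-1}$. This gives the second estimate and the lower bound in the first. The upper bound follows by passing to the complement.
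\end{proof}

Fix an entry $(i,j)$ and write $\tau=\tau_{ij}$. For $V\subset\mathcal Y$ and $\xi\in\R$, let $V+\xi$ be the translate of $V$ by $\xi$ in this entry. Let $u(s)\in G$ be the elementary matrix with $s$ in position $(i,m+j)$. Then
\begin{equation}\label{eq:shift}
E(\bt)+\xi=\big(u(e^{\tau(\bt)}\xi)E\big)(\bt),\qquad\|\operatorname{Ad}u(s)\|_{\rm op}\ll(1+|s|)^2.
\end{equation}
Define
\[\osc(V,\sigma)=\sup_{|\xi|\le e^{-\sigma}}\PP\big(V\triangle(V+\xi)\big).\]
This is non-increasing in $\sigma$ and subadditive under Boolean operations. For all $V,W\subset\mathcal Y$,
\begin{equation}\label{eq:CS}
|\cov(V,W)|\le\osc(V,\sigma)+\Big(e^\sigma\int_{|\xi|\le e^{-\sigma}}|\cov(W,W+\xi)|\,d\xi\Big)^{1/2}.
\end{equation}
To see this, replace $1_W$ by the average of $1_{W+\xi}$ over $0\le\xi\le e^{-\sigma}$. This changes the covariance by at most $\osc(V,\sigma)$. Then apply the Cauchy--Schwarz inequality.

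\begin{proposition}\label{prop:dec}
There is $\delta>0$ with the following property. Let $E,E'$ be $K$-almost smooth and $\lfloor\bt\rfloor,\lfloor\bt'\rfloor\ge D>0$. Put $W=E(\bt)$ and $W'=E'(\bt')$. Then for every entry $(i,j)$ and every $V\subset\mathcal Y$:
\begin{itemize}
\item[(1)] $\osc(W,\tau(\bt)+D)\ll Ke^{-\delta D}$;
\item[(2)] $|\cov(V,W)|\ll\osc(V,\tau(\bt)-D)+Ke^{-\delta D}$;
\item[(3)] if $|\bt-\bt'|\ge D$, then $\PP(W\cap W')=\mu(E)\mu(E')+O(Ke^{-\delta D})$;
\item[(4)] if $\tau(\bt)\le\tau(\bt')$, then $|\cov(V,W\cap W')|\ll\osc(V,\tau(\bt)-D)+Ke^{-\delta D}$.
\end{itemize}
\end{proposition}

\begin{proof}
In each step, $\delta$ is an exponent for which Lemma \ref{lem:sets} and the earlier steps hold.

(1) For $|s|\le e^{-D}$ the set $E\triangle u(s)E$ is $O(K)$-almost smooth and lies in $\partial_{O(|s|)}E$. Apply Lemma \ref{lem:sets} and \eqref{eq:shift}.

(2) For $|s|\le e^{\delta D/4}$ the set $E\cap u(s)E$ is $O(Ke^{\delta D/2})$-almost smooth. By Lemma \ref{lem:sets},
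\[|\cov(W,W+e^{-\tau(\bt)}s)|\ll Ke^{-\delta D/2}+K(1+|s|)^{-\delta}.\]
Use \eqref{eq:CS} with $\sigma=\tau(\bt)-\delta D/4$.

(3) After exchanging $\bt$ and $\bt'$ if necessary, some entry has $\tau(\bt')\ge\tau(\bt)+D$. For this entry apply (1) to $W$ and (2) to $W'$ with $V=W$, both with $D/2$ in place of $D$. Then use Lemma \ref{lem:sets}.

(4) We have $W\cap W'=(E\cap a_{\bt-\bt'}E')(\bt)$. There is $c_1\in(0,1)$ such that
\begin{equation}\label{eq:merge}
E\cap a_{\bt-\bt'}E'\text{ is $O(Ke^{\delta D/2})$-almost smooth if }|\bt-\bt'|\le c_1D.
\end{equation}
In that case (2) applies. Suppose then that $|\bt-\bt'|>c_1D$, and put $c_2=\delta c_1/12$.

Assume first that $\tau(\bt')\ge\tau(\bt)+2c_2D$. Then (1) and (2), with $c_2D$ in place of $D$, bound $\cov(V\cap W,W')$, $\cov(W,W')$ and $\cov(V,W)$. These three bounds give the claim.

Otherwise take $\sigma=\tau(\bt)-c_2D$. For $|\xi|\le e^{-\sigma}$, the intersection of $W\cap W'$ with its translate by $\xi$ is
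\[(E\cap u(s)E)(\bt)\cap(E'\cap u(s')E')(\bt'),\qquad s=e^{\tau(\bt)}\xi,\quad|s|\le|s'|\le e^{3c_2D}.\]
Both subsets of $\X$ here are $O(Ke^{6c_2D})$-almost smooth. By (3) with $c_1D$ in place of $D$, and by Lemma \ref{lem:sets},
\[|\cov(W\cap W',(W\cap W')+\xi)|\ll Ke^{-\delta c_1D/2}+K(1+|s|)^{-\delta}.\]
Now \eqref{eq:CS} finishes the proof.
\end{proof}

We come to the main result of this section. Its induction is of the kind used for the Lov\'asz local lemma.

\begin{theorem}\label{thm:poisson}
Fix $C\ge1$ and an entry $(i,j)$. Let $T$ be large in terms of $C$, and put $L=(\log T)^2$. Let $R_1,\dots,R_M$, with $M\le T^C$, be disjoint symmetric sets of masses $p_\nu$. Let $\bt_\nu$ be times, $\tau_\nu=\tau(\bt_\nu)$, and $V\subset\mathcal Y$. Assume:
\begin{itemize}
\item[(1)] $\lfloor\bt_\nu\rfloor\ge L$, and $[a_{\bt_\nu}R_\nu]$ is $C$-almost smooth;
\item[(2)] $\sum_\nu p_\nu\le C\log T$, and $\sum_{\tau_\nu\in I}p_\nu\le T^{-1/2}$ for every interval $I$ of length $2L$;
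\item[(3)] $\PP(V)\ge T^{-C}$ and $\osc(V,\min_\nu\tau_\nu-L)\le e^{-L}$.
\end{itemize}
Then
\[\PP\{A\in V:\Lambda_A\notin[R_\nu]\text{ for all }\nu\}=\PP(V)\,e^{-\sum p_\nu}\big(1+O_C(T^{-1/3})\big).\]
\end{theorem}

\begin{proof}
Put $W_\nu=\{A:\Lambda_A\in[R_\nu]\}=[a_{\bt_\nu}R_\nu](\bt_\nu)$. Up to negligible errors,
\[\PP(W_\nu)=p_\nu+O(p_\nu^2),\qquad\PP(W_\iota\cap W_\nu)\ll p_\iota p_\nu\quad(\iota\ne\nu).\]
The first estimate follows from Lemma \ref{lem:sets} and \eqref{eq:rogers}. So does the second when $|\bt_\iota-\bt_\nu|\le c_1L$, in view of \eqref{eq:merge}. For other pairs it follows from Proposition \ref{prop:dec}(3).

Order the indices so that $\tau_\nu$ is non-decreasing. Put $V_\nu=V\setminus\bigcup_{\iota<\nu}W_\iota$ and $P_\nu=\PP(V_\nu)$. Let $\nu^*$ be the least index with $\tau_{\nu^*}>\tau_\nu-2L$. By Proposition \ref{prop:dec}(1) and assumption (3), $\osc(V_{\nu^*},\tau_\nu-L)$ is negligible. Since $V_{\nu^*}\subset V_{\iota^*}$ for $\iota\le\nu$,
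\[0\le\PP(V_{\nu^*}\cap W_\nu)-(P_\nu-P_{\nu+1})\le\sum_{\nu^*\le\iota<\nu}\PP(V_{\iota^*}\cap W_\iota\cap W_\nu).\]
Parts (2) and (4) of Proposition \ref{prop:dec} now give, up to a negligible error,
\begin{equation}\label{eq:rec}
P_\nu-P_{\nu+1}=p_\nu P_{\nu^*}+O\Big(p_\nu\sum_{\nu^*\le\iota\le\nu}p_\iota P_{\iota^*}\Big).
\end{equation}

We prove by induction that
\[P_{\nu+1}=P_\nu e^{-p_\nu+\theta_\nu},\qquad|\theta_\nu|\le T^{-2/5}p_\nu+T^{-C-1}.\]
Suppose this holds for all indices below $\nu$. By assumptions (2) and (3), $P_\nu\ge T^{-2C}/2$ and $P_{\iota^*}=P_\nu(1+O(T^{-1/2}))$ for $\nu^*\le\iota\le\nu$. Hence \eqref{eq:rec} reads $P_{\nu+1}/P_\nu=1-p_\nu+O(p_\nu T^{-1/2})$, up to a negligible error. As $p_\nu\le T^{-1/2}$, this closes the induction for large $T$. Finally, $\sum|\theta_\nu|\ll_CT^{-1/3}$.
\end{proof}

\section{Uniform multiplicative approximation}\label{sec:mult}

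Let $T$ be large and $T^{-1}\le\lambda\le2\log T$. Put
\[\eta=\frac{\lambda}{c_{m,n}e^TT^{N-2}},\qquad F=F(T,\lambda)=\{A:\mm_A(e^T)\ge\eta\}.\]
Then $A\notin F$ exactly when $\Lambda_A$ meets
\[\mathcal R=\{(\bx,\by)\in[-1,1]^m\times(\R^n\setminus\{0\}):\Pi(\bx)<\eta,\ \Pi_+(\by)<e^T\}.\]
Since $\mathcal R$ is preserved by scalar contractions, this is equivalent to $\Lambda_A\in[\mathcal R]$.

\subsection{The bulk of $\mathcal R$}
Put $H=(\log T)^3$, and use the coordinates $s_i=-\log|x_i|$ and $s_{m+j}=\log|y_j|$. The \emph{bulk} $\mathcal R^\circ\subset\mathcal R$ is defined by
\[\min_ls_l\ge H,\qquad\eta T^{-2}\le\Pi(\bx)<\eta,\qquad e^TT^{-2}\le\Pi(\by)<e^T.\]
Let $\sigma=\sum_{i\le m}s_i$ and $\sigma'=\sum_{j\le n}s_{m+j}$. On the bulk both equal $T+O(\log T)$. Lebesgue measure becomes $2^Ne^{\sigma'-\sigma}d\boldsymbol s$, so
\begin{align}
p(\mathcal R^\circ)&=c_{m,n}\int e^{-\sigma}(\sigma-mH)^{m-1}d\sigma\int e^{\sigma'}(\sigma'-nH)^{n-1}d\sigma'\notag\\
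&=\lambda\big(1+O(H/T)\big).\label{eq:mass}
\end{align}

Cut the bulk into $O(T^N)$ \emph{cells} by the conditions $\boldsymbol s\in\boldsymbol z+[0,1)^N$, $\boldsymbol z\in\Z^N$. To a nonempty cell $R$ attach the time $\bt$ that agrees with $\boldsymbol z$ outside the first coordinate. On the bulk $T^{-O(1)}\le\Pi(\bx)\Pi(\by)\le1$, so $-O(\log T)\le t_1-z_1\le O(1)$. Therefore $\lfloor\bt\rfloor\ge H/2$, and $a_{\bt}R$ lies in a fixed cube. In each orthant the sets $\{\Pi(\bx)\ge c\}$ and $\{\Pi(\by)\ge c\}$ are convex. By Example \ref{ex}, $[a_{\bt}R]$ is $O(1)$-almost smooth.

For given $\sigma,\sigma'$, the point $\boldsymbol s$ is uniformly distributed on a product of two simplices of size $T+O(H)$. At least one of them has positive dimension, as $N\ge3$. Also $\tau_{ij}(\bt)=s_i+s_{m+j}+O(\log T)$ on each cell. With $\gamma=10^{-N}$ we get, for every entry $(i,j)$:
\begin{itemize}
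\item[(a)] the cells with $\tau_{ij}(\bt)$ in an interval of length $h\ge\log T$ have total mass $O(\lambda h/T)$;
\item[(b)] the cells with $\tau_{ij}(\bt)\ge1.7T$ have total mass at least $\gamma\lambda$.
\end{itemize}
For (b), note that $s_i-H$ and $s_{m+j}-H$ both exceed nine tenths of their largest possible values with probability $10^{2-N}$.

Thus every family of cells satisfies assumptions (1) and (2) of Theorem \ref{thm:poisson}.

\subsection{Proof of Theorem \ref{thm:tail}}
Put $\kappa=\gamma/3$. We prove a local statement.

\begin{proposition}\label{prop:one}
Let $V\subset\mathcal Y$ be a cube and $T\ge T_0(V)$. For $T^{-1}\le\lambda\le(1+\kappa)\log T$,
\[\PP(V\cap F(T,\lambda))=e^{-\lambda}\big(\PP(V)+O(T^{-\kappa})\big).\]
\end{proposition}

Theorem \ref{thm:tail} is the case $V=\mathcal Y$, the range $\lambda<1/T$ following by monotonicity.

\begin{proof}
Let $F^\circ=\{A:\Lambda_A\notin[\mathcal R^\circ]\}\supset F$. Since $\osc(V,\sigma)\le2e^{-\sigma}$, Theorem \ref{thm:poisson} and \eqref{eq:mass} give
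\[\PP(V\cap F^\circ)=\PP(V)e^{-\lambda}(1+O(T^{-1/3})).\]
It remains to prove that $\PP(F^\circ\setminus F)\ll T^{-\kappa}e^{-\lambda}$.

If $A\in F^\circ\setminus F$, then $\Lambda_A$ has a vector $(\bx,\bq)$ in $\mathcal R\setminus\mathcal R^\circ$. For each $\bq\ne0$, the point $A\bq$ is uniformly distributed modulo $\Z^m$. There are $O(e^TT^{n-1})$ admissible $\bq$, and the admissible $\bx$ have volume $O(\eta T^{m-1})$. The same count shows that vectors with $\Pi(\bx)<\eta T^{-2}$ or $\Pi_+(\bq)<e^TT^{-2}$ occur with probability $O(\lambda T^{-2})$, which is acceptable.

Call the remaining vectors \emph{wall vectors}. They have some $|x_l|>e^{-H}$ or some $|q_l|<e^H$. Either condition gains a factor $O(H/T)$ in the count above. So a wall vector exists with probability $O(\lambda H/T)$. This bound alone is too weak.

Put $\beta=(\eta T^{-2})^{1/m}$. Every wall vector satisfies $|x_i|\ge\beta$ and $|q_j|\le e^{T/n}$ for some $(i,j)$. Let $V_{ij}$ be the event that there is a wall vector with these two properties. It is a union over $\bq$ of events $A\bq\in\Omega_{\bq}+\Z^m$. Each line in the $i$-th coordinate direction meets $\Omega_{\bq}$ in $O(1)$ intervals. The projection of $\Omega_{\bq}$ along this direction lies in $\{\prod_{l\ne i}|x_l|\le\eta/\beta\}$, so it has measure $O(T^m\eta/\beta)$. Translation by $\xi$ in the entry $(i,j)$ moves $A\bq$ by $q_j\xi$ in this direction. Since $1/m+1/n\le3/2$, for this entry
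\[\osc(V_{ij},1.6T)\ll e^{-1.6T}e^{T/n}\cdot e^TT^{n-1}\cdot T^m\eta/\beta\le e^{-T/20}.\]
Either $\PP(V_{ij})<T^{-2}$, or Theorem \ref{thm:poisson} applies to $V_{ij}$ and the cells in (b). In both cases
\[\PP(V_{ij}\cap F^\circ)\ll T^{-2}+\lambda HT^{-1}e^{-\gamma\lambda}\ll T^{-\kappa}e^{-\lambda},\]
because $(1-\gamma)(1+\kappa)<1-2\kappa$.
\end{proof}

\begin{proposition}\label{prop:two}
Let $(T,\lambda)$ and $(T',\lambda')$ be as in Proposition \ref{prop:one}, with $h=T'-T>0$. Then, with an implied constant independent of $V$,
\[\PP\big(V\cap F(T,\lambda)\cap F(T',\lambda')\big)\ll\PP(V)\exp\big(-\lambda-\lambda'(1-e^{-h})\big).\]
\end{proposition}

\begin{proof}
Suppose $T'\le T^2$. Take the cells for $(T,\lambda)$, together with the intersections of the cells for $(T',\lambda')$ with $\{\Pi(\by)\ge e^T\}$. These sets are disjoint. By the computation in \eqref{eq:mass}, their total mass is $\lambda+\lambda'(1-e^{-h})+o(1)$. Apply Theorem \ref{thm:poisson} with parameter $T$.

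Suppose $T'>T^2$, and put $V'=V\cap F(T,\lambda)$. Then $\PP(V')\asymp\PP(V)e^{-\lambda}$. Summing over $\bq$ as in the last proof gives $\osc(V',\sigma)\ll e^{3T-\sigma}$ for the entry $(1,1)$. Apply Theorem \ref{thm:poisson}, with parameter $T'$, to $V'$ and those cells for $(T',\lambda')$ which have $\tau_{11}(\bt)\ge5\sqrt{T'}$. By (a), their total mass is $\lambda'+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:law}}\label{sec:law}
Write $\lambda(T)=\lambda_\psi(e^T)$. By the Lebesgue density theorem, $D^\times(\psi)$ is null once its complement fills a fixed positive proportion of every cube. If $\liminf\lambda(T)<\infty$, this follows from Proposition \ref{prop:one}. So let $\lambda(T)\to\infty$, and assume for now that $\lambda(T)\le(1+\kappa)\log T$.

Since $\psi$ is non-increasing, for large $T$ and all $h\ge0$ we have
\begin{equation}\label{eq:growth}
\lambda(T+h)\le e^{2h}\lambda(T).
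\end{equation}
Choose $T_1$ large, with $\lambda\ge10$ on $[T_1,\infty)$. Put $\lambda_k=\lambda(T_k)$ and $T_{k+1}=T_k+1/\lambda_k$. Then $T_k\to\infty$. By \eqref{eq:growth}, $\lambda_{k+1}-3\le\lambda(T)\le\lambda_k+3$ on $[T_k,T_{k+1}]$. Hence
\[e^{-\lambda_k}\ll\int_{T_k}^{T_{k+1}}\lambda(T)e^{-\lambda(T)}dT\ll e^{-\lambda_{k+1}},\]
and the integral in the theorem converges if and only if $\sum e^{-\lambda_k}$ does.

\emph{Convergence.} Suppose $\mm_A(e^T)\ge\psi(e^T)$ for some $T\in[T_k,T_{k+1}]$. Then $\mm_A(e^{T_k})\ge\psi(e^{T_{k+1}})$, so $A\in F(T_k,\lambda_{k+1}-3)$. This set has measure $O(e^{-\lambda_{k+1}})$. By the Borel--Cantelli lemma, $D^\times(\psi)$ has full measure.

\emph{Divergence.} Put $F_k=F(T_k,\lambda_k)$. For $k<l$ write $h=T_l-T_k$ and
\[B_{kl}=\exp(-\lambda_k-\lambda_l(1-e^{-h})).\]
If $e^h\ge\lambda_l$, then $B_{kl}\le e^{1-\lambda_k-\lambda_l}$. Suppose that $e^h<\lambda_l$, and put $\bar\lambda=\max(\lambda_k,\lambda_l)$. Treating $\lambda_l\ge\lambda_k/2$ and $\lambda_l<\lambda_k/2$ separately, we find
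\[B_{kl}\le(e^{-\lambda_k}+e^{-\lambda_l})\exp\big(-\tfrac14\bar\lambda\min(h,1)\big).\]
By \eqref{eq:growth}, $l-k\le he^{2h}\lambda_k$. This is at most $e^2h\bar\lambda$ if $h\le1$, and at most $\bar\lambda^4$ if $h>1$. So in all cases
\[B_{kl}\ll e^{-\lambda_k-\lambda_l}+(e^{-\lambda_k}+e^{-\lambda_l})\exp\big(-(l-k)^{1/4}/30\big).\]
Fix a cube $V$, discard finitely many indices, and let $\Sigma_r=\sum_{k\le r}e^{-\lambda_k}\to\infty$. Propositions \ref{prop:one} and \ref{prop:two} give
\[\sum_{k\le r}\PP(V\cap F_k)\gg\PP(V)\Sigma_r,\qquad\sum_{k,l\le r}\PP(V\cap F_k\cap F_l)\ll\PP(V)(\Sigma_r^2+\Sigma_r).\]
By the Kochen--Stone inequality \cite{KS}, $\PP(V\cap\limsup F_k)\gg\PP(V)$, uniformly in $V$. Hence $D^\times(\psi)$ is null.

Finally we remove the upper bound on $\lambda$. Let $\psi_*$ correspond to $\lambda(T)=(1+\kappa)\log T$. It is eventually decreasing, and $D^\times(\psi_*)$ has full measure by the convergence case. Since $D^\times(\min(\psi,\psi_*))=D^\times(\psi)\cap D^\times(\psi_*)$, replacing $\psi$ by $\min(\psi,\psi_*)$ changes neither the measure of $D^\times(\psi)$ nor the convergence of the integral. \qed

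\section{Kesten's theorem for fixed boxes}\label{sec:kesten}

Translating $P$, we may take $\bx=0$. Write $P=\bb_0+\sum_{i=1}^d[0,1]\bb_i$ and $T=\log Q$, and let $\EE$ denote integration over $\ba\in\R^d/\Z^d$. We use the classical fact that $\bk\cdot\ba$ and $\bk'\cdot\ba$ are independent modulo $1$ when $\bk,\bk'\in\Z^d$ are not parallel.

\subsection{Fourier coefficients}
The Fourier coefficients $c_{\bk}$ of $f_P$ satisfy $c_0=0$ and
\[|c_{\bk}|\ll w(\bk):=\prod_{i=1}^d\max(1,|\bk\cdot\bb_i|)^{-1}.\]
When no factor in the denominator vanishes,
\[c_{\bk}=\frac{\Theta(\bk)}{\prod_{i=1}^d\bk\cdot\bb_i},\qquad\Theta(\bk)=\frac{\vol P}{(2\pi i)^d}\,e(-\bk\cdot\bb_0)\prod_{i=1}^d\big(1-e(-\bk\cdot\bb_i)\big).\]
The \emph{weight} of a set of frequencies is the sum of $w$ over it. Put
\begin{gather*}
\mathcal K=\{\bk\ne0:w(\bk)\ge Q^{-3}\},\\
\mathcal B=\{\bk:\min_{1\le i\le d}|\bk\cdot\bb_i|\ge T,\ w(\bk)\ge T^{d+1}/Q\}.
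\end{gather*}
A function on $\Z^d$ is \emph{almost periodic} if it is a uniform limit of linear combinations of characters. We write $\mathcal M$ for the limit of averages over large centred cubes.

\begin{lemma}\label{lem:w}
\begin{itemize}
\item[(1)] In the coordinates $s_i=\log\max(1,|\bk\cdot\bb_i|)$, every unit cube has weight $O(1)$. Also $w(g\bk)\ll w(\bk)/g$ for $\bk\ne0$ and $g\in\mathbb N$.
\item[(2)] The set $\mathcal K\cap g\Z^d$ has weight $O(T/g+T^d/g^2)$, and $\mathcal B\cap g\Z^d$ has weight $O(1/g+T^d/g^2)$. Both are empty unless $g\ll Q^3$.
\item[(3)] Let $\Phi$ be almost periodic, or such a function multiplied by the indicator $1_{\rm prim}$ of the primitive vectors. Then the sum of $\Phi(\bk)w(\bk)$ over those $\bk\in\mathcal B$ with prescribed signs of $\bk\cdot\bb_1,\dots,\bk\cdot\bb_d$ is $(\mathcal M(\Phi)+o(1))T^d/(d!\vol P)$.
\end{itemize}
\end{lemma}

\begin{proof}
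The points $(\bk\cdot\bb_i)_{i=1}^d$ form a lattice of covolume $\vol P$. This gives (1).

For (2), write $\bk=g\bk'$ and round each $\bk'\cdot\bb_i$ towards zero, to an integer $z_i$. Each $\boldsymbol z$ arises $O(1)$ times. It contributes $O(\prod_{z_i\ne0}|gz_i|^{-1})$, or $O(1/g)$ if $\boldsymbol z=0$. The total is $O(\sum_{r=1}^d(T/g)^r)$. On $\mathcal B$, each vanishing $z_i$ gives a further factor $1/T$, which reduces the term $r=1$ to $O(1/g)$.

For (3), tile the space of the points $(\bk\cdot\bb_i)_i$ by cubes of side $\sqrt T$. On those meeting $\mathcal B$, the function $w$ is constant up to a factor $1+o(1)$. The average of an almost periodic function over such a cube tends to its mean, uniformly in the cube. The cubes on the boundary of $\mathcal B$ have weight $o(T^d)$, and the region has volume $(1+o(1))T^d/d!$ in the coordinates $s_i$. The factor $1_{\rm prim}$ is inserted by M\"obius inversion: by (2), the divisors $g>M$ contribute $O(T+T^d/M)$.
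\end{proof}

\subsection{Reduction to resonant terms}
Let $\mathcal D(\theta)=\sum_{q=1}^Qe(q\theta)$, so that $S_Q=\sum c_{\bk}\mathcal D(\bk\cdot\ba)$ in $L^2$. Fix $K,M\ge1$, and a smooth even function $\chi:\R\to[0,1]$ supported in $[-1,1]$ with $\chi(0)=1$. Put
\[\epsilon_{\bk}=w(\bk)T^{-d},\qquad\chi_{\bk}(\theta)=\chi\big(\|\theta\|/(K\epsilon_{\bk})\big).\]
Let $\mathcal B_0$ be the set of primitive $\bk\in\mathcal B$ with $\bk\cdot\bb_1>0$. For $\bk\in\mathcal B_0$ define the real function
\[Y_{\bk}(\theta)=T^{-d}\sum_{0<|g|\le M}c_{g\bk}\mathcal D(g\theta)\chi_{g\bk}(g\theta).\]

\begin{lemma}\label{lem:red}
For fixed $t,K,M$, as $Q\to\infty$,
\[\EE\,e^{itS_Q/T^d}=\EE\prod_{\bk\in\mathcal B_0}e^{itY_{\bk}(\bk\cdot\ba)}+O\big(|t|K^{-1/2}+K/M\big)+o(1).\]
\end{lemma}

\begin{proof}
The frequencies outside $\mathcal K$ contribute at most $Q(\sum_{\bk\notin\mathcal K}|c_{\bk}|^2)^{1/2}=o(1)$ to $S_Q$ in $L^2$. For $\bk\in\mathcal K$, put $h_{\bk}=(1-\chi_{\bk})\mathcal D$ if $w(\bk)\ge1/Q$, and $h_{\bk}=\mathcal D$ otherwise. We estimate $U=\sum_{\mathcal K}c_{\bk}h_{\bk}(\bk\cdot\ba)$.

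The Fourier coefficients of $\chi_{\bk}$ have sum $1$. Those with $|l|\ge r$ have absolute sum $O((1+K\epsilon_{\bk}r)^{-2})$. So for $w(\bk)\ge1/Q$,
\[|\hat h_{\bk}(l)|\ll(1+K\epsilon_{\bk}|l|)^{-2}+(1+K\epsilon_{\bk}|l-Q|)^{-2}.\]
For $w(\bk)<1/Q$ we have $\hat h_{\bk}=1_{[1,Q]}$ and $Q\le1/(K\epsilon_{\bk})$. In both cases
\[|\hat h_{\bk}|\ll1,\qquad\sum_{l\in j\Z}|\hat h_{\bk}(l)|\ll1+\frac1{jK\epsilon_{\bk}}\quad(j\ge1).\]
Only parallel pairs contribute to the variance of $U$. Write such a pair as $\bk=g\bk_0$, $\bk'=g'\bk_0$, with $\bk_0$ primitive and $|g|\le|g'|$. The equation $l\bk=l'\bk'$ forces $l$ to be a multiple of $g'/\gcd(g,g')$. Therefore
\[\operatorname{Var}U\ll\sum_{\substack{\bk,\bk'\in\mathcal K\\ \bk\parallel\bk'}}w(\bk)w(\bk')+\frac{T^d}K\sum_{\bk'\in\mathcal K}w(\bk')\sum_{g=1}^{|g'|}\frac{\gcd(g,g')}{|g'|}.\]
The first sum is $O(T^2)$ by Lemma \ref{lem:w}(1). The innermost sum is at most the number of divisors of $g'$. Summing Lemma \ref{lem:w}(2) over $g$, and using $d\ge2$, we get $\operatorname{Var}U\ll T^2+T^{2d}/K$.

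Next, $\EE U=\sum_{w(\bk)\ge1/Q}c_{\bk}\hat h_{\bk}(0)$. The terms outside $\mathcal B$ have weight $O(T^{d-1}\log T)$. On $\mathcal B$ we have $Q\epsilon_{\bk}\ge T$, so the evenness of $\chi$ gives $\hat h_{\bk}(0)=-\frac12+o(1)$. Also $c_{\bk}=\pm\Theta(\bk)w(\bk)$ there, with the sign of $\prod_i\bk\cdot\bb_i$. By Lemma \ref{lem:w}(3) the $2^d$ sign patterns cancel, and $\EE U=o(T^d)$. Thus $T^{-d}\EE|U|\ll K^{-1/2}+o(1)$.

What remains of $S_Q$ is $\sum_{w(\bk)\ge1/Q}c_{\bk}(\chi_{\bk}\mathcal D)(\bk\cdot\ba)$. Its $\bk$-th term is nonzero with probability at most $2K\epsilon_{\bk}$. By Lemma \ref{lem:w}(1) and (2), the frequencies not of the form $g\bk_0$ with $\bk_0\in\mathcal B_0$ and $0<|g|\le M$ have weight $O(T^d/M)+o(T^d)$. Deleting them proves the lemma.
\end{proof}

For large $Q$, the function $Y_{\bk}$ is supported on the disjoint intervals $\theta=a/b+\epsilon_{\bk}u$, $|u|\le K$, where $a/b$ runs over the reduced fractions modulo $1$ with $b\le M$. On such an interval $Y_{\bk}(\theta)=y_{\bk,b}(u,Q\epsilon_{\bk}u)+O_M(\epsilon_{\bk})$, where
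\begin{equation}\label{eq:y}
y_{\bk,b}(u,v)=\frac1u\sum_{0<|g|\le M,\ b\mid g}\frac{c_{g\bk}}{w(\bk)}\,\frac{e(gv)-1}{2\pi ig}\,\chi\Big(\frac{|g|^{d+1}u}K\Big).
\end{equation}
Here $c_{g\bk}/w(\bk)=\pm\Theta(g\bk)g^{-d}$, with a sign independent of $g$. Put $G_{\bk,b}=e^{ity_{\bk,b}}-1$. Define two functions of $\theta$, vanishing off these intervals, and a constant:
\[Z^2_{\bk}=G_{\bk,b}(u,Q\epsilon_{\bk}u),\qquad Z^1_{\bk}=\int_0^1G_{\bk,b}(u,v)\,dv,\qquad Z^0_{\bk}=\int_0^1Z^1_{\bk}\,d\theta.\]
We regard them as functions of $\ba$ through $\theta=\bk\cdot\ba$. As $\sum\epsilon_{\bk}^2=o(1)$, the product in Lemma \ref{lem:red} may be replaced by $\prod(1+Z^2_{\bk})$.

\subsection{Separation of scales}

\begin{proposition}\label{prop:sep}
For fixed $t,K,M$, as $Q\to\infty$,
\[\EE\prod_{\bk\in\mathcal B_0}(1+Z^2_{\bk})=\exp\Big(\sum_{\bk\in\mathcal B_0}Z^0_{\bk}\Big)+o(1).\]
\end{proposition}

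\begin{proof}
Constants here may depend on $t,K,M$, and all estimates are uniform in $\bk$. We have $|1+Z^r_{\bk}|\le1$, $\EE|Z^r_{\bk}|\ll\epsilon_{\bk}$ and $\sum_{\mathcal B_0}\epsilon_{\bk}\ll1$. Attach to $\bk$ the two \emph{depths}
\[\tau^1_{\bk}=\log(\bk\cdot\bb_1/\epsilon_{\bk})<\tau^2_{\bk}=\log(Q\,\bk\cdot\bb_1),\]
which lie in $[0,2T]$. By Lemma \ref{lem:w}(1), the $\bk$ with a depth in a given interval of length $h\ge1$ satisfy $\sum\epsilon_{\bk}\ll h/T$.

Let $\mathsf A_\sigma$ be the average over the translations $\ba\mapsto\ba+\xi\bb_1$ with $0\le\xi\le e^{-\sigma}$. We claim:
\begin{itemize}
\item[(i)] if $r\in\{1,2\}$ and $\sigma\ge\tau^r_{\bk}+\log T$, each of these translations changes $Z^r_{\bk}$ by $o(\epsilon_{\bk})$ in $L^1$;
\item[(ii)] if $\sigma\le\tau^2_{\bk}-\log T$, then $\EE|\mathsf A_\sigma(Z^2_{\bk}-Z^1_{\bk})|=o(\epsilon_{\bk})$;
\item[(iii)] if $\sigma\le\tau^1_{\bk}-\log T$, then $\EE|\mathsf A_\sigma(Z^1_{\bk}-Z^0_{\bk})|^2=o(\epsilon_{\bk})$.
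\end{itemize}
The functions $G_{\bk,b}$ are bounded by $2$, and are uniformly Lipschitz on $|u|\ge u_0$ for each $u_0>0$. In (i) the relevant arguments move by at most $1/T$, which proves (i). As $\theta$ crosses an interval of length $1/Q$, the variable $v=Q\epsilon_{\bk}u$ runs through one period while $u$ moves by at most $1/T$. So the moving average of $Z^2_{\bk}-Z^1_{\bk}$ over length $1/Q$ is $o(\epsilon_{\bk})$ in $L^1$. In (ii) we average over at least $T$ such lengths, which proves (ii). In (iii) we average $\theta$ over length at least $T\epsilon_{\bk}$. Hence $|\mathsf A_\sigma Z^1_{\bk}|\ll1/T$ everywhere, and $\EE|\mathsf A_\sigma Z^1_{\bk}|^2\ll\epsilon_{\bk}/T$. This proves (iii).

Fix $J$ and put $\sigma_j=2Tj/J$ for $0\le j\le J$. Delete every $\bk$ with a depth within $\log T$ of some $\sigma_j$. This changes both sides of the proposition by $o(1)$. Let $Z_{\bk,j}=Z^r_{\bk}$, where $r$ is the number of depths of $\bk$ below $\sigma_j$, and put $\Xi_j=\prod_{\bk}(1+Z_{\bk,j})$. Then $\Xi_J$ is the product we want, and $\Xi_0=\exp(\sum Z^0_{\bk})+o(1)$.

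Fix $j<J$, and let $\mathcal I$ be the set of $\bk$ with a depth in $(\sigma_j,\sigma_{j+1})$. Put
\[\omega=\prod_{\bk\notin\mathcal I}(1+Z_{\bk,j}),\qquad X=\sum_{\bk\in\mathcal I}(Z_{\bk,j+1}-Z_{\bk,j}).\]
Numbers with $|1+z_k|\le1$ satisfy $|\prod(1+z_k)-1-\sum z_k|\le\sum_{k<l}|z_kz_l|$. Since $\sum_{\mathcal I}\epsilon_{\bk}\ll1/J$, pairwise independence gives
\[\EE(\Xi_{j+1}-\Xi_j)=\EE(\omega X)+O(J^{-2}),\qquad\EE|X|^2\ll1.\]
By (i), the translations in $\mathsf A_{\sigma_j}$ change $\omega$ by $o(1)$ in $L^1$. As $|\omega|\le1$, the same holds in $L^2$. Therefore $\EE(\omega X)=\EE(\omega\,\mathsf A_{\sigma_j}X)+o(1)$.

Now $X$ is a sum of terms $Z^r_{\bk}-Z^{r-1}_{\bk}$ with $\tau^r_{\bk}\ge\sigma_j+\log T$. After averaging, those with $r=2$ contribute $o(1)$ in $L^1$ by (ii). Those with $r=1$ are pairwise independent with mean zero, so they contribute $o(1)$ in $L^2$ by (iii). Hence $\EE(\omega X)=o(1)$.

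Summing over $j$ gives $\EE\,\Xi_J=\Xi_0+O(1/J)+o(1)$, and $J$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kesten}}
The function \eqref{eq:y} is odd in $u$. With $\varphi$ denoting Euler's function, this gives
\[Z^0_{\bk}=-\epsilon_{\bk}\sum_{b\le M}\varphi(b)\int_0^1\!\int_\R\big(1-\cos ty_{\bk,b}(u,v)\big)\,du\,dv.\]
The integrand is $O_t(\min(1,b^{-2d-2}u^{-2}))$, uniformly in $K,M,\bk$. This majorant has integral $O_t(b^{-d-1})$, and $\sum\varphi(b)b^{-d-1}<\infty$. Recall that $\int_\R(1-\cos(a/u))\,du=\pi|a|$. By dominated convergence, $Z^0_{\bk}/\epsilon_{\bk}\to-\pi|t|\,\Gamma(\bk)$ uniformly in $\bk$ as $K,M\to\infty$, where
\[\Gamma(\bk)=\sum_{b\ge1}\varphi(b)\int_0^1\Big|\sum_{g\ne0,\ b\mid g}\Theta(g\bk)\frac{e(gv)-1}{2\pi g^{d+1}}\Big|\,dv.\]
This is a continuous function of $(\bk\cdot\bb_0,\dots,\bk\cdot\bb_d)$ modulo $\Z^{d+1}$, so it is almost periodic. By Lemma \ref{lem:w}(3), $\pi\sum_{\mathcal B_0}\epsilon_{\bk}\Gamma(\bk)$ tends to
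\begin{equation}\label{eq:rho}
\rho=\frac{2^{d-1}\pi}{d!\,\vol P}\,\mathcal M(\Gamma1_{\rm prim}).
\end{equation}
In Lemma \ref{lem:red} and Proposition \ref{prop:sep}, let $Q\to\infty$, then $M\to\infty$, then $K\to\infty$. This proves the limit formula.

If the vertices of $P$ are distinct modulo $\Z^d$, then $\Theta$ is a nontrivial combination of distinct characters. So $|\Theta|$ is bounded away from zero on a set of positive lower density. The vectors whose coordinates have greatest common divisor above $M$ have density $O(1/M)$. Hence, for large $M$, $\max_{g\le M}|\Theta(g\bk)|$ is bounded away from zero on a set of primitive $\bk$ of positive lower density. The term $b=1$ gives $\Gamma(\bk)\ge|\Theta(g\bk)|/(2\pi g^{d+1})$ for every $g\ge1$. Thus $\rho>0$.

Finally, let $\bb_0$ lie outside the countable set $\mathbb Q^d+\sum_{i\ge1}\mathbb Q\bb_i$. Then every character $e(\bk\cdot\sum_{i=0}^dn_i\bb_i)$ with $n_0\ne0$ has mean zero on each subgroup $g\Z^d$. By M\"obius inversion, \eqref{eq:rho} takes the same value for all such $\bb_0$. \qed

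\end{document}
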